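# The geometric Satake equivalence for split real groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every split real reductive group, we identify the whole monoidal category of spherical perverse sheaves on the real affine Grassmannian with the category of finite-dimensional weight modules over an explicit Hopf algebra. For $\mathrm{PGL}_2(\mathbb R)$, one block of this equivalence is a theorem of Macerato and Taylor. For $\mathrm{GL}_n(\mathbb R)$ and its simply laced analogues, every simple sheaf is, up to a sign character, a convolution of two simple modules for Lusztig's quantum group at a fourth root of unity.

## 1. Introduction

Let $G$ be a split connected reductive group over $\mathbb R$. Put $\mathcal O=\mathbb R[[t]]$, $\mathcal K=\mathbb R((t))$ and $\mathrm{Gr}=G(\mathcal K)/G(\mathcal O)$. Let $k$ be an algebraically closed field of characteristic zero, and fix $\mathbf i=\sqrt{-1}\in k$. We study the category $\mathcal P=\mathcal P_G$ of $G(\mathcal O)$-equivariant perverse $k$-sheaves supported on finitely many orbits of $\mathrm{Gr}$, with its convolution product.

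### 1.1. Previous results

- Nadler [Na] identified a semisimple tensor subcategory of the real Satake category for every real form. For split $G$ it is $\operatorname{Rep}\check G$.
- Chen and Nadler [CN, Introduction] conjectured that the whole category is braided and that the weight functors form a fibre functor. They predicted that it is the representation category of some quantum supergroup at a root of unity.
- Macerato and Taylor [MT] treated $\mathrm{PGL}_2(\mathbb R)$. They constructed the projectives and identified a block on the odd component, as an abelian category, with the principal block of quantum $\mathrm{SL}_2$ at $\mathbf i$.
- Satake equivalences are known for several non-split groups: $\mathrm{GL}_n(\mathbb H)$ [CMNO], the Lorentzian and octonionic groups [CO], and $\mathrm U(p,q)$ [CDMN]. The twisted relative Satake category described in [CY] is a different, semisimple category.

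To my knowledge, $\mathcal P_G$ has not been described for any split group with an irreducible root system of rank at least two. We describe it, with its monoidal structure, for all split groups.

### 1.2. The main theorem

Fix a split maximal torus and a Borel subgroup $T\subset B$. Let $\Lambda$ and $X^*$ be the cocharacter and character lattices. Let $\alpha_i$ be the simple roots, and put $a_{ij}=\langle\alpha_i,\alpha_j^\vee\rangle$.

Fix $\rho\in\frac12X^*$ with $\langle\rho,\alpha_i^\vee\rangle=1$ for all $i$. The half-sum of the positive roots gives the usual perversity. Other choices shift it on each component of $\mathrm{Gr}$ and are needed for Levi subgroups.

Put $\Gamma=\Lambda\oplus X^*/2X^*$. For $s\in\{0,1\}$ put $\beta_{is}=(\alpha_i^\vee,s\alpha_i)\in\Gamma$. Define functions of $(\lambda,\chi)\in\Gamma$ by
$$n_i=\langle\alpha_i,\lambda\rangle,\qquad \kappa=\mathbf i^{\langle2\rho,\lambda\rangle},\qquad z=\kappa^2,$$
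$$K_{is}=\kappa(-1)^{sn_i},\qquad K_i'=\kappa^{-1}(-1)^{\langle\chi,\alpha_i^\vee\rangle},\qquad p_{is}=\tfrac12(1-K_{is}K_i')\in\{0,1\}.$$
They act diagonally on $\Gamma$-graded vector spaces.

**Definition.** An object of $\mathcal C=\mathcal C_G$ is a finite-dimensional $\Gamma$-graded vector space with *raising operators* $e_{is},E_i$ of degrees $\beta_{is},(2\alpha_i^\vee,0)$ and *lowering operators* $f_{is},F_i$ of the opposite degrees. Write $\{a,b\}=ab+ba$. For each $i$, omitted from the notation, we require
$$\{e_s,e_r\}=\{f_s,f_r\}=0,\qquad \{e_s,f_r\}=\delta_{sr}p_s,\tag{R1}$$
$$[E,e_s]=[F,f_s]=0,\qquad [E,f_s]=(1-p_s)e_s,\qquad [F,e_s]=(1-p_s)f_s,\tag{R2}$$
$$[E,F]=H:=\tfrac12\Big(n-\sum_sp_s[e_s,f_s]\Big).\tag{R3}$$
For $i\ne j$ we require
$$e_{is}f_{jr}+(-1)^{sa_{ij}}f_{jr}e_{is}=0,\qquad [E_i,f_{jr}]=[e_{is},F_j]=0,\qquad [E_i,F_j]=0.\tag{R4}$$
No Serre relations are imposed. Tensor products are defined, for each $i$, by
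$$\begin{aligned}
\Delta e_s&=e_s\otimes1+K_s\otimes e_s,&\quad \Delta E&=E\otimes1+z\otimes E+\textstyle\sum_sK_se_s\otimes e_s,\\
\Delta f_s&=f_s\otimes1+K'\otimes f_s,&\Delta F&=F\otimes1+z\otimes F+\textstyle\sum_sK'f_s\otimes f_s.
\end{aligned}\tag{1}$$

**Theorem A.** *For every split connected reductive group $G$ over $\mathbb R$, the weight functors lift to a monoidal equivalence $\mathcal P_G\simeq\mathcal C_G$.*

Let $\operatorname{Rep}_{\mathbf i}(\check G)$ be the category of finite-dimensional $\Lambda$-graded modules for Lusztig's divided power quantum group at $\mathbf i$. Write $L(\lambda)$ for its simple objects.

**Theorem B.** *Suppose $G$ is simply laced, with simply connected derived group and connected centre; for example, $G=\mathrm{GL}_n$. There are two exact fully faithful functors $\Psi',\Psi'':\operatorname{Rep}_{\mathbf i}(\check G)\to\mathcal P_G$ that preserve simple objects and weight multiplicities. Up to a character of $\pi_0G(\mathbb R)$, every simple object of $\mathcal P_G$ has the form*
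$$\Psi'L(\lambda')*\Psi''L(\lambda''),\qquad n_i(\lambda'')\in\{0,1\}.$$

Section 7 gives $\lambda'$ and $\lambda''$ explicitly and recovers the main theorem of [MT]. We make no claims about braidings or derived categories.

Several ideas in the proof are borrowed. The use of fusion with hyperbolic localization follows [MV, MT]. The reduction to rank one uses the crystals of Braverman and Gaitsgory [BG]. Section 6 adapts Lusztig's use of tensor products of highest and lowest weight modules [Lu, Ch. 23].

## 2. The category $\mathcal C$

For a generator $y$, let $K_y$ be the character in the term $K_y\otimes y$ of (1). Extend this multiplicatively to words. For a raising word of degree $(\nu,\psi)$ and a lowering word of degree $(-\nu,\psi)$, the results are respectively
$$\kappa^{\operatorname{ht}\nu}(-1)^{\langle\psi,\lambda\rangle}\quad\text{and}\quad\kappa^{-\operatorname{ht}\nu}(-1)^{\langle\chi,\nu\rangle}.$$
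So $K_y$ depends only on $\deg y$. If one of $x,y$ is raising and the other is lowering, then
$$K_y(\deg x)=K_x(\deg y)=\pm1.\tag{2}$$
Put $[y,x]_K=yx-K_y(\deg x)xy$. Call an operator $x$ *skew-primitive* if $\Delta x=x\otimes1+g\otimes x$ for a character $g$ of $\Gamma$.

The next lemma uses only the degrees and (1).

**Lemma 2.1.** *Let $x$ be a homogeneous polynomial in the lowering operators with $\Delta x=x\otimes1+K_x\otimes x$. Then $[e_{is},x]_K$ is skew-primitive. If it vanishes for both $s$, then $[E_i,x]$ is skew-primitive. The same holds with raising and lowering exchanged. Finally, each expression in (R4) is skew-primitive once the preceding ones vanish.*

*Proof.* By (2), the cross terms cancel in the twisted commutator of $y\otimes1+K_y\otimes y$ and $x\otimes1+K_x\otimes x$. If $[e_{is},x]_K=0$, then (2) also shows that $K_{is}e_{is}\otimes e_{is}$ commutes with $x\otimes1$ and $K_x\otimes x$. It therefore commutes with their product $K_xx\otimes x$. These observations and their mirror images give all the assertions. ∎

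We check that (1) preserves the relations. Lemma 2.1 handles (R4). Now fix $i$ and put $g_s=1-2p_s$. The functions $z,g_s$ commute with all operators of index $i$. The characters $K_s,K'$ anticommute with $e_r,f_r$ and commute with $E,F$. Also
$$zK'=g_sK_s,\qquad \Delta p_s=p_s\otimes1+g_s\otimes p_s.$$
This gives (R1) and the first two relations in (R2). Dropping $s$, we have
$$[\Delta E,\Delta f]=(1-p)e\otimes1+gK\otimes(1-p)e+pK\otimes e-ge\otimes p=(1-\Delta p)\Delta e.$$
The last relation in (R2) is symmetric to this one.

For (R3), put $h=[e,f]$, so that $\Delta h=h\otimes1+g\otimes h-2K'e\otimes f+2Kf\otimes e$. Then $[\Delta E,\Delta F]-H\otimes1-1\otimes H$ is the sum over $s$ of
$$(\Delta p)(K'e\otimes f-Kf\otimes e)-\tfrac12(gp\otimes h+gh\otimes p).$$
This expression equals $-\frac12(\Delta(ph)-ph\otimes1-1\otimes ph)$, as required.

Let $U$ be the algebra generated by our operators and by the characters and additive functions on $\Gamma$, subject to the grading and (R1)–(R4). It is a bialgebra generated by a pointed coalgebra with invertible group-like elements. Hence it is a Hopf algebra with bijective antipode, and $\mathcal C$ is rigid. The functions together with the raising, or the lowering, operators generate Hopf subalgebras $U^{\ge0}$ and $U^{\le0}$. The relations give $U=U^{\le0}U^{\ge0}=U^{\ge0}U^{\le0}$.

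A nonzero homogeneous vector is *singular* if all raising operators kill it, and *cosingular* if all lowering operators kill it. As usual, a simple object is determined by its highest weight.

Call $\gamma=(\lambda,\chi)$ *dominant* if $n_i\ge p_{i0}+p_{i1}$ at $\gamma$ for all $i$. Since $n_i\equiv p_{i0}+p_{i1}\pmod 2$, this means that $\lambda$ is dominant and that $\langle\chi,\alpha_i^\vee\rangle$ is even whenever $n_i(\lambda)=0$.

**Lemma 2.2.** *Singular vectors have dominant weight. The $\Lambda$-character of any object of $\mathcal C$ is invariant under the Weyl group.*

*Proof.* Fix $i$, an $\alpha_i^\vee$-string, and the values of $p_0,p_1$. The triple $(E,H,F)$ and the triples $(e_s,[e_s,f_s],f_s)$ with $p_s=1$ are $\mathfrak{sl}_2$-triples. Each commutes with the Cartan elements of the others. So the spectrum of $n=2H+\sum p_s[e_s,f_s]$ is symmetric. On a singular vector, $H$ acts by $\frac12(n-p_0-p_1)$, which must be nonnegative. ∎

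## 3. Geometric preliminaries

### 3.1. Conventions

For dominant $\lambda$, let $j_\lambda:\mathrm{Gr}^\lambda\to\mathrm{Gr}$ be the inclusion of the orbit of $t^\lambda$. Its perverse local systems lie in degree $\langle\rho,w_0\lambda\rangle$. As in [MT], degrees may be half-integers. Tensor products of complexes use the strictly associative rule
$$d(a\otimes b)=da\otimes b+\mathbf i^{2|a|}a\otimes db.$$

Let $S^\mu$ and $T^\mu$ be the orbits of $t^\mu$ under the loop groups of the positive and negative maximal unipotent subgroups. We use the following facts from [MV, Na].

- The complex varieties $S^\mu\cap\mathrm{Gr}^\lambda$ and $T^\mu\cap\mathrm{Gr}^\lambda$ are empty unless $w_0\lambda\le\mu\le\lambda$. They have pure dimensions $\langle\rho,\mu-w_0\lambda\rangle$ and $\langle\rho,\lambda-\mu\rangle$. These numbers bound the dimensions of the real loci, and "top" below refers to them.
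- The intersections $S^{w_0\lambda}\cap\overline{\mathrm{Gr}^\lambda}$ and $T^\lambda\cap\overline{\mathrm{Gr}^\lambda}$ are points.
- Convolution is t-exact [Na, §3.8].

The group $M=T(\mathbb R)[2]$ has character group $X^*/2X^*$. It meets every component of $G(\mathcal O)$, so morphisms in $\mathcal P$ are just $M$-equivariant morphisms. The stabilizer of $t^\lambda$ has component group
$$M/\langle\alpha_i^\vee(-1):n_i(\lambda)=0\rangle.$$
Thus the irreducible equivariant perverse local systems $\mathcal L_\gamma$ have rank one and are indexed by dominant $\gamma=(\lambda,\chi)$. We label them so that $M$ acts by $\chi$ on the fibre of $\mathcal L_\gamma\otimes\mathrm{or}$ at $t^\lambda$, where $\mathrm{or}$ is the orientation sheaf. Put
$$\mathcal I_!(\gamma)={}^pH^0j_{\lambda!}\mathcal L_\gamma\twoheadrightarrow\mathrm{IC}(\gamma)\hookrightarrow\mathcal I_*(\gamma)={}^pH^0j_{\lambda*}\mathcal L_\gamma.$$

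**Lemma 3.1.** *A nonsplit extension $0\to\mathrm{IC}(\gamma)\to A\to\mathrm{IC}(\gamma')\to0$ embeds in $\mathcal I_*(\gamma)$ or is a quotient of $\mathcal I_!(\gamma')$.*

*Proof.* One of the two orbits is open in the support, and $A$ is semisimple on it. Adjunction gives a map $A\to\mathcal I_*(\gamma)$ that is nonzero on the socle, or a map $\mathcal I_!(\gamma')\to A$ that surjects onto the head. ∎

### 3.2. Hyperbolic localization

We include a proof of the real form of Braden's theorem [Br]. Let $Y\subset\mathbb P^N\times\mathbb A^m$ be a closed real subvariety stable under a linear $\mathbb G_m$-action on the first factor. Let $Y^0$ be its real fixed locus. Let $Y\xleftarrow{a_\pm}Y^\pm\xrightarrow{q_\pm}Y^0$ be the attracting and repelling correspondences.

**Lemma 3.2.** *Let $A$ be a constructible complex that is locally constant along $\mathbb R_{>0}$-orbits. Restriction of sections with support gives an isomorphism*
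$$q_{-*}a_-^!A=(R\Gamma_{Y^-}A)|_{Y^0}\longrightarrow R\Gamma_{Y^0}(A|_{Y^+})=q_{+!}a_+^*A.$$

*Proof.* The two equalities are the contraction lemma [KS, Prop. 3.7.5]. Locally we may embed $Y$ in a representation $V^+\times V^0\times V^-$. Choose size functions on $V^\pm$ with $|tv^\pm|=t^{\pm1}|v^\pm|$.

By the localization triangles, we must compare the cohomology of
$$\{0<|v^+|<\epsilon\}\times B_\epsilon\times\{|v^-|<\epsilon\}$$
with that of its subset $v^-=0$, as $\epsilon\to0$. Here $B_\epsilon$ is a ball around a point $y\in V^0$.

The quotient by $\mathbb R_{>0}$ is given by $(v^+,v^0,v^-)\mapsto|v^+|^{-1}\cdot(v^+,v^0,v^-)$, where the dot is the action. It maps the displayed set, with interval fibres, onto $\Sigma\times B_\epsilon\times\{|v^-|<\epsilon^2\}$, where $\Sigma=\{|v^+|=1\}$. The complex $A$ descends to the quotient. Since $\Sigma$ is compact, both limits are $R\Gamma(\Sigma\times\{y\}\times0,A)$. ∎

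The lemma and the dimension bounds show that $R\Gamma_c(S^\mu,A)=R\Gamma_{T^\mu}(A)$ is concentrated in degree $\langle\rho,\mu\rangle$ for $A\in\mathcal P$. Call this $M$-module $\omega_\mu(A)$. Then $\omega=\bigoplus\omega_\mu$ is Nadler's exact faithful functor to $\Gamma$-graded spaces. We have
$$\omega_\mu\mathcal I_!(\gamma)=H_c^{\rm top}(S^\mu\cap\mathrm{Gr}^\lambda,\mathcal L_\gamma),\qquad
\omega_\mu\mathcal I_*(\gamma)=H^{BM}_{\rm top}(T^\mu\cap\mathrm{Gr}^\lambda,\mathcal L_\gamma\otimes\mathrm{or}),\tag{3}$$
where the local systems are unshifted.

Let $L$ be a standard Levi subgroup, equipped with the same $\rho$. Let $r_L$ be hyperbolic localization to $\mathrm{Gr}_L$. Base change gives $\omega^G=\omega^Lr_L$. Since weight functors detect perversity, $r_L$ sends $\mathcal P_G$ to $\mathcal P_L$. Restrictions of sections with support compose, so the identification $\omega^G=\omega^Lr_L$ is the same in the attracting and repelling descriptions.

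### 3.3. Monoidal structures

**Lemma 3.3.** *The functors $\omega$ and $r_L$ are monoidal, and so is the identification $\omega^G=\omega^Lr_L$.*

*Proof.* Let $C=\{x_1<\dots<x_m\}\subset\mathbb R^m$. Call a complex on a space over $\overline C$ *extended* if it is the derived direct image of its restriction over $C$. Morphisms between extended complexes extend uniquely from $C$.

Given $A_1,\dots,A_m\in\mathcal P$, form their twisted product on the Beilinson–Drinfeld convolution space over $\overline C$ [MV, §5]. Locally it is an external product with the constant sheaf on $\overline C$, so it is extended. Its proper direct image $\mathcal A$ on the Beilinson–Drinfeld Grassmannian is also extended. Over $C$ this is $A_1\boxtimes\dots\boxtimes A_m$. Over a face, the colliding factors are convolved.

The repelling description in Lemma 3.2 shows that $r_L\mathcal A$ is extended. The attracting description shows that $r_L$ commutes with external products and with restriction to faces. So the Künneth isomorphism over $C$ extends uniquely to an $M$-equivariant isomorphism between $r_L\mathcal A$ and the family built from the $r_LA_j$.

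Likewise, the $!$-direct image to $\overline C$ of $\mathcal A$ restricted to the global $S^\mu$ is extended and constant on $C$. Hence it is constant.

For $m=2$, restriction to the origin defines the monoidal structures. Uniqueness of extension gives their compatibility. For $m=3$, restriction to the two closed faces gives associativity. ∎

## 4. Semisimple rank one

Let $i_\mu$ be the inclusion of the point $t^\mu$.

**Proposition 4.1.** *If $G$ has semisimple rank one, then $\omega$ carries natural operators $e_s,f_s,E,F$ satisfying (R1)–(R3) and (1). They have the following properties.*

(a) *A vector of $\omega_\mu(A)$ killed by the raising operators comes from $H^{\langle\rho,\mu\rangle}(i_\mu^!A)$.*

(b) *A functional on $\omega_\mu(A)$ that kills the images of the raising operators factors through $H^{\langle\rho,\mu\rangle}(i_\mu^*A)$.*

The group $G$ is the product of a split torus $T'$ with $\mathrm{GL}_2$, $\mathrm{SL}_2$ or $\mathrm{PGL}_2$. Until §4.5 we take $G=\mathrm{GL}_2\times T'$.

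Both $\mathcal P$ and $\mathcal C$ decompose according to the *type* $(p_0,p_1)\in(\mathbb Z/2)^2$, which is additive under products. In $\mathcal P$, the type records the action of the central element $\alpha^\vee(-1)$ and the parity of $n$. The orbits of positive dimension retract to $\mathbb{RP}^1$, and $\mathcal L_\gamma$ has monodromy $(-1)^{p_0}$ on them.

Let $\operatorname{ch}$ denote the trace of $q^n$ on $\omega$. We use two known calculations.

- A simple sheaf of type $(0,0)$ with highest weight $n=2m$ has character $\sigma_m=q^{2m}+q^{2m-4}+\dots+q^{-2m}$. This is Nadler's theorem; see [MT, Prop. 2.4.1].
- If $n(\lambda)=n>0$, the nonempty intersections in (3) are a point, $\mathbb R^n$, and $\mathbb R^d\setminus\mathbb R^{d-1}$ for $0<d<n$ [MT, Prop. 2.2.1]. So $\omega\mathcal I_!(\gamma)$ and $\omega\mathcal I_*(\gamma)$ have dimension $2n$.

### 4.1. The operators $e_0$ and $e_1$

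Filter $\mathrm{Gr}$ by the closures of the $S^\mu$. Let $e_0:\omega_\mu\to\omega_{\mu+\alpha^\vee}$ be the connecting homomorphism. It is $M$-equivariant.

The filtration extends to the two-point family of Lemma 3.3, where the connecting map is a morphism of constant sheaves on $\overline C$. Over $C$ it is the product filtration. The Leibniz rule therefore gives $\Delta e_0=e_0\otimes1+\kappa\otimes e_0$.

To define $e_1$, view a point of $\mathrm{Gr}_{\mathrm{GL}_2}$ as a lattice $\mathcal E$. Let $o$ be the orientation local system of the bundle $t^{-N}\mathcal O^2/\mathcal E$, for $N$ large and even.

On $S^\mu$ this bundle has graded pieces $t^{-N}\mathcal O/t^{\mu_j}\mathcal O$ for $j=1,2$. Their monomial bases, in this order, trivialize $o$. Nothing changes when $N$ increases by $2$. The element $\operatorname{diag}(a,b)\in M$ acts on the trivialization by $a^{\mu_1}b^{\mu_2}$. Hence the connecting map for $A\otimes o$ is an operator $\partial$ on $\omega(A)$ of degree $\beta_1$.

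In the two-point family, replace $t^N$ by $((t-x_1)(t-x_2))^N$. On the global $S^\mu$ the graded pieces become
$$Q_j=\mathbb R[t]/(t-x_1)^{\mu_j'+N}(t-x_2)^{\mu_j''+N},\qquad \mu'+\mu''=\mu.$$
The bases $1,t,t^2,\dots$ orient them continuously over $\overline C$.

For $x_1<x_2$, the Chinese remainder isomorphism $Q_j\simeq Q_j'\oplus Q_j''$ has determinant a power of $x_2-x_1$, which is positive. The extra factors $(x_1-x_2)^{\pm N}$ arising in local coordinates are also positive. So our orientation differs from the product orientation only by interchanging $Q_1''$ and $Q_2'$. This contributes $(-1)^{\mu_2'\mu_1''}$. Conjugating the Leibniz rule by that sign gives
$$\Delta\partial=\partial\otimes(-1)^{\mu_1}+\kappa(-1)^{\mu_2}\otimes\partial.$$
Thus $e_1=c\,\partial\,(-1)^{\mu_1}$ satisfies (1) for every $c\in k^\times$. We choose $c$ below.

### 4.2. Objects with both structures

Let $\mathcal D$ be the category of sheaves $A\in\mathcal P$ equipped with a $\mathcal C$-structure on $\omega(A)$ that extends its grading and its operators $e_0,e_1$. It is abelian and monoidal, with exact faithful monoidal functors to $\mathcal P$ and $\mathcal C$. We write products by juxtaposition.

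If $n=p_0=p_1=0$ at $\gamma$, then $D_\gamma=\mathrm{IC}(\gamma)$, with zero operators, is an invertible object of $\mathcal D$.

Choose weights $\varpi_s=((1,0),\chi_s)$ with $p_s=1$ and $p_{1-s}=0$, and put $V_s=\mathrm{IC}(\varpi_s)$. Then $V_0$ is the Möbius local system on $\mathbb{RP}^1$, and $V_1$ is the constant one. The cellular differential of a circle is nonzero for the former and zero for the latter. Tensoring with $o$ interchanges them. Thus $e_s\ne0$ and $e_{1-s}=0$ on $\omega(V_s)$.

Choose a basis $v_-,v_+=e_sv_-$. Setting $f_sv_+=v_-$ and $f_{1-s}=E=F=0$ makes $V_s$ an object of $\mathcal D$.

*Commutation.* In $\mathcal D$ we have
$$V_0V_1\simeq V_1V_0,\qquad D_\gamma V_s\simeq V_sD_\gamma.\tag{4}$$
Indeed, in each of $\mathcal P$ and $\mathcal C$, the two sides are simple with the same highest weight. For $V_0V_1$, simplicity holds because dominant weights of type $(1,1)$ have $n\ge2$. The isomorphism in $\mathcal P$ and the isomorphism in $\mathcal C$ both commute with $e_0,e_1$. These operators generate the space from its lowest weight line, so the two isomorphisms are proportional.

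*Squares.* In $\mathcal P$, the object $V_s^2$ has character $\sigma_1+2$. Its composition factors are $\mathrm{IC}(2\varpi_s)$ and two copies of $D_s:=D_{2\varpi_s-\beta_s}$.

Neither the span of the extreme weights nor the middle weight space is stable under $e_s$. So $\mathrm{IC}(2\varpi_s)$ is neither a subobject nor a quotient. We therefore have an injection and a surjection
$$D_s\hookrightarrow V_s^2\twoheadrightarrow D_s.\tag{5}$$
In the middle weight space, both the kernel and the image of $e_s$ equal the line $\ell$ spanned by $v_+\otimes v_-+K_sv_-\otimes v_+$. Hence the image of the injection is $\ell$. The kernel of the surjection is the sum $\ell'$ of $\ell$ and the extreme weight spaces.

Since $\{e_s,f_s\}=0$ here, $\ell$ and $\ell'$ are $U$-submodules. So (5) lies in $\mathcal D$. The formula for $\ell$ shows that its two maps are a nondegenerate copairing and pairing. With (4), this shows that $V_s$ is dualizable in $\mathcal D$, with dual $V_sD_s^{-1}$.

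As $2\varpi_0=2\varpi_1$, the subquotients $\ell'/\ell$ for $s=0,1$ are isomorphic in $\mathcal P$. The $\mathcal C$-structure on each is determined by the nonzero operator $E$. By (1), this operator is proportional to $c^2$ for $s=1$ and independent of $c$ for $s=0$. We choose $c$ so that the two structures agree, and call the common subquotient $W\in\mathcal D$. By (4), it commutes with each $D_\gamma$ up to isomorphism.

### 4.3. The objects of type $(1,1)$

Let $\mathcal D_0\subset\mathcal D$ consist of the subquotients of finite sums of words in $V_0,V_1$ and the $D_\gamma$.

Write $V=V_s$ and $D=D_s$. The zigzag composites formed from (5) are invertible. So the filtration of $V^2$ splits after tensoring with $V$ on either side:
$$V^3\simeq VW\oplus(VD)^{\oplus2}\simeq WV\oplus(VD)^{\oplus2}.\tag{6}$$

Nesting two copies of the pairing gives a perfect pairing $V^2\otimes V^2\to D^2$. The annihilator of $\ell$ on either side is $e_s$-stable and contains the extreme weights, so it is $\ell'$. This gives a nonzero map $W^2\to D^2$ in $\mathcal D$. Dually we get a nonzero map $D^2\to W^2$.

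By (1), $W^m$ is the usual $\mathfrak{sl}_2$-module $(k^2)^{\otimes m}$, with $e_s=f_s=0$. The composite $W^2\to D^2\to W^2$ is thus a nonzero multiple of the antisymmetrizer. By Schur–Weyl duality, every $\mathcal C$-endomorphism of $W^m$ lies in $\mathcal D$. So $W^m$ decomposes in $\mathcal D$ into the symmetric powers $W_j$, twisted by invertible objects.

By (4) and (6), every word of type $(1,1)$ is now a direct sum of objects
$$X_{j,\gamma}=V_0W_jV_1D_\gamma.$$
These have dimension $4(j+1)$. Their highest weights have $n=2j+2$ and run exactly once through the dominant weights of type $(1,1)$.

*In $\mathcal C$.* On type $(1,1)$, the $e_s,f_s$ generate the Clifford algebra $\operatorname{Mat}_4(k)$, which commutes with $E,H,F$. So this part of $\mathcal C$ is semisimple. A singular vector with $n=2j+2$ generates a simple module of dimension $4(j+1)$. Hence the simple objects are exactly the $X_{j,\gamma}$.

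*In $\mathcal P$.* We show by induction on $j$ that $X_{j,\gamma}$ is simple. Its character is $\tau\sigma_j$, where $\tau=\sigma_1+2$, and this has constant term $2$.

Let $A$ be the composition factor of highest weight. Any other factor is some $X_{l,\gamma'}$ with $l<j$. By the constant term, there is at most one. If there is one, then
$$\operatorname{ch}(A*V_0*V_1)=\tau^2(\sigma_j-\sigma_l),\qquad \tau^2=\sigma_2+4\sigma_1+5.$$
The coefficient of $\sigma_l$ is at most $4$ in $\tau^2\sigma_j$ and at least $5$ in $\tau^2\sigma_l$. This is impossible, because a sheaf of type $(0,0)$ has character in $\sum\mathbb N\sigma_m$.

So $X_{j,\gamma}$ is simple, of dimension $2n$. It therefore equals the corresponding $\mathcal I_!$ and $\mathcal I_*$. By Lemma 3.1, the type $(1,1)$ part of $\mathcal P$ is semisimple.

We conclude that $\mathcal D_0\to\mathcal P$ and $\mathcal D_0\to\mathcal C$ are equivalences on type $(1,1)$.

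### 4.4. The other types

In any of the three categories, call $YB^*$ *special* if $Y$ has type $(1,1)$ and $B\in\{1,V_0,V_1,V_0V_1\}$. Since $\operatorname{Hom}(X,YB^*)=\operatorname{Hom}(XB,Y)$, both functors are bijective on morphisms into special objects. Their images contain all special objects.

An object $X$ of a single type embeds by coevaluation in a special object $(XB)B^*$. So every object is the kernel of a map between finite sums of special objects. By exactness, both functors are equivalences.

This gives the natural operators on $\omega$. It also shows that every submodule of $\omega(A)$ comes from a subobject of $A$.

For (a), a nonzero such vector generates a submodule with weights $\le\mu$, and $\mu$ is dominant. The corresponding subobject $A'$ is supported on $\overline{\mathrm{Gr}^\mu}$, which meets $T^\mu$ only in $t^\mu$. So $\omega_\mu(A')$ is the costalk.

For (b), the functional factors through a quotient with weights $\ge\mu$, because $U=U^{\ge0}U^{\le0}$. The support of this quotient meets $S^\mu$ only in $t^\mu$.

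### 4.5. The other groups

Let $G'=\mathrm{SL}_2\times T'$, and extend its $\rho$ to $G$. Then $\mathrm{Gr}_{G'}$ is a union of components of $\mathrm{Gr}_G$. The group $G'(\mathcal O)$ and the scalar matrices with positive constant term generate a subgroup of index two in $G(\mathcal O)$. So every object of $\mathcal P_{G'}$ is a summand of a restriction from $\mathcal P_G$, and
$$\operatorname{Hom}_{G'}(A,B)=\operatorname{Hom}_G(A,B)\oplus\operatorname{Hom}_G(A,B*D_{(0,\alpha)}).$$
By (1), each generator $x$ acts on $\omega(B*D_\gamma)$ as $x\otimes1$. Thus the operators commute with all $G'$-morphisms, and they pass to summands.

Let $G'=\mathrm{PGL}_2\times T'$, and pull its $\rho$ back to $G$. A sheaf on a component of $\mathrm{Gr}_{G'}$ pulls back to any component of $\mathrm{Gr}_G$ above it. Two such lifts differ by convolution with some $D_{((m,m),0)}$. By the same observation, the operators do not depend on the lift.

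In both cases the maps of Beilinson–Drinfeld Grassmannians identify the families in Lemma 3.3. So the relations, (1), (a) and (b) are inherited. This proves Proposition 4.1. ∎

## 5. The functor in arbitrary rank

Let $L_i$ be the Levi subgroup with simple root $\alpha_i$. Proposition 4.1 and the identity $\omega^G=\omega^{L_i}r_{L_i}$ give operators $e_{is},f_{is},E_i,F_i$ on $\omega$. They satisfy (R1)–(R3) and (1).

**Proposition 5.1.** *Let $\gamma=(\lambda,\chi)$ be dominant.*

(a) *Every singular vector of $\omega\mathcal I_*(\gamma)$ lies in its highest weight line.*

(b) *The raising operators generate $\omega\mathcal I_!(\gamma)$ from its lowest weight line.*

*Proof.* We start with (b). Let $\mu\ne w_0\lambda$, and put $Z=S^\mu\cap\mathrm{Gr}^\lambda$. Let $Z_i\subset Z$ be the fibre over $t^\mu$ of the projection to $\mathrm{Gr}_{L_i}$. It is closed in $Z$.

By [BG], the irreducible components of the complex varieties $Z$, for varying $\mu$, form the crystal $B(\lambda)$. A component lies in $Z_i$ exactly when it is at the bottom of its $i$-string. Only the lowest weight element of $B(\lambda)$ has this property for all $i$. So $\bigcap_iZ_i$, and hence its real locus, has less than top dimension.

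Let $\phi$ be a functional on $\omega_\mu\mathcal I_!(\gamma)$ that kills the images of all raising operators. By (3), it is a top Borel–Moore class on $Z$ with local coefficients. By Proposition 4.1(b) and base change, it comes from $Z_i$ for each $i$.

Top Borel–Moore classes form a sheaf, so $\phi$ is supported on $\bigcap_iZ_i$. By dimension, $\phi=0$. This proves (b).

For (a), let $\mu\ne\lambda$. A singular vector of weight $\mu$ is a top Borel–Moore class on $T^\mu\cap\mathrm{Gr}^\lambda$. By Proposition 4.1(a), it is supported on the fibre over $t^\mu$ of each projection to $\mathrm{Gr}_{L_i}$. The dimension statement for the opposite Borel subgroup shows that it vanishes. ∎

**Lemma 5.2.** *Let $A\in\mathcal P$ and $u\in\omega_\mu(A)$. Let $\lambda$ be sufficiently dominant, put $\mathcal I=\mathcal I_*(\lambda,0)$, and let $v_\lambda$ span $\omega_\lambda(\mathcal I)$. There is a vector*
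$$w=u\otimes v_\lambda+(\text{terms whose second factor has weight}<\lambda)$$
*that is a sum of images of highest weight vectors under morphisms $\mathcal I_!(\lambda+\mu,\chi)\to A*\mathcal I$.*

*Proof.* Evaluation on highest weight vectors embeds
$$\mathcal H=\bigoplus_\chi\operatorname{Hom}(\mathcal I_!(\lambda+\mu,\chi),A*\mathcal I)$$
in the joint kernel of the raising operators on $\omega_{\lambda+\mu}(A*\mathcal I)$.

Take a nonzero vector in this kernel, and consider its terms whose second factor has maximal height. By (1), those second factors are killed by all raising operators. By Proposition 5.1(a), they are multiples of $v_\lambda$. So taking the coefficient of $v_\lambda$ embeds $\mathcal H$ in $\omega_\mu(A)$. It remains to compare dimensions.

By adjunction and t-exactness of convolution,
$$\dim\mathcal H=\dim H^{\langle\rho,\lambda+\mu\rangle}\,i_{\lambda+\mu}^!(A*j_{\lambda*}\mathcal L_{(\lambda,0)}).$$
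We compute the costalk on the fibre of the convolution map. This fibre consists of the points $y\in\operatorname{supp}A$ such that $(y,t^{\lambda+\mu})$ has relative position $\lambda$.

Write $y=gt^{\mu'}$, with $g$ in a fixed bounded subset of the negative unipotent loop group. For large $\lambda$ we have $t^{-\lambda-\mu}g^{-1}t^{\lambda+\mu}\in G(\mathcal O)$. The relative position is then $\lambda+\mu-\mu'$. So the fibre is $T^\mu\cap\operatorname{supp}A$.

The projection $\mathrm{pr}:\mathrm{Gr}\,\tilde\times\,\mathrm{Gr}^\lambda\to\mathrm{Gr}$ is a bundle of manifolds. Hence $A\,\tilde\boxtimes\,\mathcal L_{(\lambda,0)}$ is $\mathrm{pr}^!A[-\langle\rho,\lambda\rangle]$ tensored with a rank one local system. That local system is trivial on the fibre above, which contracts to $t^\mu$. By base change, the costalk is $R\Gamma_{T^\mu}(A)[-\langle\rho,\lambda\rangle]$. Thus $\dim\mathcal H=\dim\omega_\mu(A)$. ∎

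**Proposition 5.3.** *The relations (R4) hold on $\omega$.*

*Proof.* Treat the expressions $x$ in (R4) in the order listed. By Lemma 2.1, we may assume $x$ is skew-primitive. Its $\Lambda$-degree is $a\alpha_i^\vee-b\alpha_j^\vee$ with $a,b>0$, which is neither positive nor negative.

So $x$ kills the highest weight vector of every $\omega\mathcal I_!(\gamma)$. For the same reason, it maps no weight space of $\omega(\mathcal I)$ to weight $\lambda$. In Lemma 5.2 we therefore have $xw=0$, while the coefficient of $v_\lambda$ in $xw$ is $xu$. Hence $xu=0$. ∎

We have obtained an exact faithful monoidal functor $\Phi:\mathcal P\to\mathcal C$.

**Proposition 5.4.** *Every submodule of $\Phi A$ comes from a subobject of $A$, and $\Phi$ is fully faithful.*

*Proof.* By Proposition 5.1(a), $\Phi\mathcal I_*(\gamma)$ has a simple socle, generated by its highest weight line. By Proposition 5.1(b) and Lemma 2.2, $\Phi\mathcal I_!(\gamma)$ is generated by its highest weight line, so it has a simple head.

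Thus $\Phi\,\mathrm{IC}(\gamma)$ is simple of highest weight $\gamma$. This proves the first assertion for semisimple $A$. By Lemma 3.1, $\Phi$ also sends nonsplit extensions of two simple objects to nonsplit extensions.

For general $A$, use induction on length. It suffices to treat a simple submodule $Y\subset\Phi A$. Choose a simple subobject $A'\subset A$. If $Y\ne\Phi A'$, the inductive hypothesis for $A/A'$ gives $Y\oplus\Phi A'=\Phi A''$, with $A''\subset A$ of length two. Then $A''$ splits, so $Y$ comes from a subobject.

Fullness follows by applying this to the graph of a module map. ∎

## 6. Essential surjectivity

Let $\mathcal C'$ be the essential image of $\Phi$. It is closed under sums, tensor products and subquotients.

Let $\mathcal F^-$ and $\mathcal F^+$ be the free algebras on the lowering and raising generators. Give $e_{is},f_{is}$ height one and $E_i,F_i$ height two. Let $J^-\subset\mathcal F^-$ be the common annihilator of all singular vectors in objects of $\mathcal C'$. Call such a vector *$N$-generic* if its annihilator agrees with $J^-$ in heights $\le N$. Define $J^+$ and $N$-generic cosingular vectors in the same way.

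**Lemma 6.1.** *For $N\ge1$ and $\gamma\in\Gamma$, objects of $\mathcal C'$ contain an $N$-generic singular vector $v$ and an $N$-generic cosingular vector $\xi$ whose weights sum to $\gamma$. For each $i$, the vectors $f_{i0}v,f_{i1}v$ are independent, and so are $e_{i0}\xi,e_{i1}\xi$.*

*Proof.* By (1), a tensor product of singular vectors is singular, and its annihilator lies in the annihilator of each factor. The part of $\mathcal F^-$ of height $\le N$ is finite-dimensional. So some finite tensor product is $N$-generic, and it stays so after tensoring with any singular vector. The same holds for cosingular vectors.

Every $(\lambda,\chi)$ with $\lambda$ regular dominant is the weight of a singular vector in $\mathcal C'$. Hence we may first choose $\xi$ sufficiently antidominant and then choose $v$ of the required weight.

Now take $\lambda$ with all $n_i(\lambda)\ge2$. The intersection $S^{w_0\lambda+\alpha_i^\vee}\cap\mathrm{Gr}^\lambda$ lies in $\mathrm{Gr}_{L_i}$ and is $\mathbb R^\times$. By (3) and Lemma 2.2, the weights $w_0\lambda+\alpha_i^\vee$ and $\lambda-\alpha_i^\vee$ have multiplicity two in $\Phi\mathcal I_!(\lambda,0)$. This module is generated by its highest weight line and also by its lowest weight line. So $J^\pm$ vanish in height one, which gives the independence. ∎

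The next lemma explains why no Serre relations are needed.

**Lemma 6.2.** *$J^-$ and $J^+$ act by zero on every object of $\mathcal C$.*

*Proof.* We treat $J^-$. The argument for $J^+$ is identical, with raising and lowering exchanged.

Let $x\in J^-$ be homogeneous of degree $\delta=(-\nu,\psi)$ and height $d$. We use induction on $d$. By Lemma 6.1 we may assume $d\ge2$.

*Step 1: $x$ is skew-primitive on $\mathcal C$.* Expanding by (1) gives
$$\Delta x=x\otimes1+K_x\otimes x+\sum_\epsilon(K_\epsilon\otimes1)x_\epsilon,\qquad x_\epsilon\in\mathcal F^-_{\delta-\epsilon}\otimes\mathcal F^-_\epsilon.$$
Here both factors of $x_\epsilon$ have height less than $d$, and $K_\epsilon$ is the character attached to words of degree $\epsilon$.

Apply this to $v\otimes v$, with $v$ $d$-generic and singular. Separating bidegrees gives $x_\epsilon(v\otimes v)=0$. So $x_\epsilon\in J^-\otimes\mathcal F^-+\mathcal F^-\otimes J^-$, and it acts by zero by induction.

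*Step 2: the case $\nu=2\alpha_i^\vee$.* By (R1), $x$ acts as $aF_i+bf_{i0}f_{i1}$ for scalars $a,b$. The four vectors $f_{is}v\otimes f_{ir}v$ are independent. Their coefficients in $x(v\otimes v)=0$ are nonzero multiples of $a$ and $b$. So $a=b=0$. From now on we exclude this case.

*Step 3: $[y,x]_K=0$ on $\mathcal C$ for every raising generator $y$.* Fix $i$ and treat $y=e_{i0},e_{i1},E_i$ in turn. By Lemma 2.1, $w=[y,x]_K$ is skew-primitive on $\mathcal C$. Moving raising operators to the right shows that on the weight $\gamma$ space of any object,
$$w=x'+x_0e_{i0}+x_1e_{i1}.$$
Here $x',x_0,x_1\in\mathcal F^-$ depend on $\gamma$ and have height less than $d$.

Choose $d$-generic $v,\xi$ of total weight $\gamma$. We have $wv=0$, because $xv=yv=0$. We have $w\xi=0$, because the $\Lambda$-degree of $w$ is not a nonnegative sum of simple coroots. So $w(v\otimes\xi)=0$.

The terms of $w(v\otimes\xi)$ whose second factor lies above $\xi$ sum to
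$$\sum_sK_{is}(\operatorname{wt}v)\,x_sv\otimes e_{is}\xi.$$
By independence, $x_sv=0$. Thus $x_s\in J^-$, and it acts by zero by induction. What remains is $x'v\otimes\xi=0$, so $x'$ also acts by zero. Since $\gamma$ was arbitrary, $w=0$.

*Step 4.* For $X\in\mathcal C$, Step 3 says that $x$ defines a $U^{\ge0}$-linear map $k_\delta\otimes X\to X$. If this map were nonzero, it would give a singular vector of weight $\delta$ in $X\otimes X^*$. But $-\nu$ is not dominant, contradicting Lemma 2.2. ∎

**Proof of Theorem A.** Let $X\in\mathcal C$ and $0\ne u\in X_\gamma$. It suffices to find a morphism from an object of $\mathcal C'$ to $X$ whose image contains $u$. Then $X$ is a quotient of an object of $\mathcal C'$, and Proposition 5.4 finishes the proof.

Choose $N$ larger than $\langle\rho,\mu-\mu'\rangle$ for all $\Lambda$-weights $\mu,\mu'$ of $X$. Choose $N$-generic $v,\xi$ of total weight $\gamma$. Put $P=Uv=\mathcal F^-v$.

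By Lemma 6.2 and the choice of $N$, the annihilator of $v$ in $\mathcal F^-$ kills $u$. So $xv\otimes1\mapsto xu$ defines a $U^{\le0}$-linear map
$$P\otimes k_{\operatorname{wt}\xi}\to X.$$
Let $P^\vee$ be the dual for which $P^\vee\otimes-$ is right adjoint to $P\otimes-$. The map corresponds to a cosingular vector $\eta\in Y=P^\vee\otimes X$. The evaluation morphism $P\otimes Y\to X$ sends $v\otimes\eta$ to $u$.

Put $Q=U(\xi,\eta)=\mathcal F^+(\xi,\eta)\subset U\xi\oplus Y$, and let $Q'$ be the kernel of $Q\to U\xi$. An element of $\mathcal F^+$ of height $\le N$ that kills $\xi$ also kills $\eta$, by Lemma 6.2. So all weights of $Q'$ lie at height greater than $N$ above that of $\xi$. The induced map $P\otimes Q\to X$ therefore kills $v\otimes Q'$.

By (1), the graded subspace of those $a\in P$ for which $a\otimes Q'$ is killed is stable under the $f_{is}$, and then under the $F_i$. So it equals $P$. The map therefore factors through $P\otimes U\xi\in\mathcal C'$, and it sends $v\otimes\xi$ to $u$. ∎

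## 7. Lusztig's quantum group

At the parameter $\mathbf i$, Lusztig's algebra is generated over its weight idempotents by $\mathsf E_i,\mathsf F_i,\mathsf E_i^{(2)},\mathsf F_i^{(2)}$. We have $\mathsf E_i^2=\mathsf F_i^2=0$. Raising and lowering generators with different indices commute. For a fixed index, on weight $n$, the formulas of [Lu, 23.1.3] give
$$[\mathsf E,\mathsf F]=[n],\qquad[\mathsf E^{(2)},\mathsf F]=[n+1]\mathsf E,\qquad[\mathsf E,\mathsf F^{(2)}]=[n-1]\mathsf F,$$
$$[\mathsf E^{(2)},\mathsf F^{(2)}]=[n]\mathsf F\mathsf E+(-1)^n\lfloor n/2\rfloor.\tag{7}$$
Here $[m]=\mathbf i^{m-1}$ for odd $m$, and $[m]=0$ for even $m$.

### 7.1. Proof of Theorem B

Choose $s_i\in\{0,1\}$ so that adjacent vertices of the Dynkin diagram receive different values. On each coset of the coroot lattice in $\Lambda$, choose a function $\chi(\lambda)\in X^*/2X^*$ with
$$\chi(\lambda+\alpha_j^\vee)=\chi(\lambda)+s_j\alpha_j,\qquad \langle\chi(\lambda),\alpha_i^\vee\rangle\equiv(1-s_i)n_i(\lambda)\pmod2.$$
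The second condition can be met at one point of the coset, because the derived group is simply connected. It propagates because $s_ja_{ji}\equiv(1-s_i)a_{ij}$. At $(\lambda,\chi(\lambda))$ we then have $p_{i,s_i}\equiv n_i$ and $p_{i,1-s_i}=0$.

Choose fourth roots of unity $u_{ij}$ with $u_{ii}=1$ and
$$u_{ji}/u_{ij}=-(-1)^{s_ia_{ij}}\mathbf i^{a_{ij}}.$$
This is possible because the right sides for $(i,j)$ and $(j,i)$ are inverse to each other. Choose functions $u_i:\Lambda\to k^\times$ with $u_i(\lambda+\alpha_j^\vee)=u_{ij}u_i(\lambda)$.

Given a module in $\operatorname{Rep}_{\mathbf i}(\check G)$, place its weight $\lambda$ space in degree $(\lambda,\chi(\lambda))$. Set $e_{i,1-s_i}=f_{i,1-s_i}=0$ and
$$\begin{aligned}
e_{i,s_i}&=\mathsf E_i\,u_i\,\mathbf i^{n_i+1},&\quad f_{i,s_i}&=\mathsf F_i\,u_i^{-1},\\
E_i&=\mathsf E_i^{(2)}u_i^2\,\mathbf i^{2n_i+1},&F_i&=-\mathbf i\,\mathsf F_i^{(2)}u_i^{-2}.
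\end{aligned}\tag{8}$$
Substitution in (7) gives (R1)–(R3). For $i\ne j$ we get
$$e_{i,s_i}f_{j,s_j}=u_{ji}u_{ij}^{-1}\mathbf i^{-a_{ij}}f_{j,s_j}e_{i,s_i}.$$
The factor is the sign required by (R4). For the divided powers it is raised to an even power, which gives the rest of (R4).

This defines $\Psi'$. Formula (8) only rescales generators on weight spaces, so morphisms and submodules are unchanged. Define $\Psi''$ in the same way, using the colouring $1-s_i$.

Now let $\gamma=(\lambda,\chi)$ be dominant. Since the centre is connected, we can choose $\lambda''\in\Lambda$ with
$$n_i(\lambda'')=p_{i,1-s_i}(\gamma).$$
Put $\lambda'=\lambda-\lambda''$, which is dominant. Let $v',v''$ be highest weight vectors of $L(\lambda'),L(\lambda'')$.

We have $\mathsf F_i^{(2)}v''=0$. The Serre relations move $\mathsf F_i^{(2)}$ past $\mathsf F_j$, up to a sign and a polynomial in $\mathsf F_i,\mathsf F_j$. Hence the $\mathsf F_i$ alone generate $L(\lambda'')$ from $v''$. By the contravariant form, the joint kernel of the $\mathsf E_i$ on $L(\lambda'')$ is $kv''$.

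Consider $Y=\Psi'L(\lambda')\otimes\Psi''L(\lambda'')$. The operators $e_{i,1-s_i}$ and $f_{i,1-s_i}$ act through the second factor, up to characters on the first. So every singular vector lies in $L(\lambda')\otimes v''$, and this subspace generates $Y$.

On that subspace, all the other generators act through the first factor. Thus $v'\otimes v''$ spans the only singular line and generates $Y$. Hence $Y$ is simple.

Its highest weight $(\lambda,\chi')$ has the same values of $p_{i,1-s_i}$ as $\gamma$. So $\chi-\chi'$ is trivial on every $\alpha_i^\vee(-1)$, and it is a character of $\pi_0G(\mathbb R)$. By Theorem A, $\mathrm{IC}(\gamma)$ is the twist of $Y$ by this character. ∎

In particular, for these groups the weight multiplicities of every simple sheaf are given by
$$\sum_\mu\dim\omega_\mu(\mathrm{IC}(\gamma))\,e^\mu=\operatorname{ch}L(\lambda')\cdot\operatorname{ch}L(\lambda'').$$

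### 7.2. The case of $\mathrm{PGL}_2(\mathbb R)$

Here $\Gamma=\mathbb Z\oplus\mathbb Z/2$, $p_0=0$ and $p_1\equiv n\pmod 2$.

On the even component, (R1)–(R3) describe the finite-dimensional $(\mathrm{SL}_2\times\mathbb Z/2)$-equivariant modules over
$$\textstyle\bigwedge\big(k^2\otimes(\mathrm{triv}\oplus\mathrm{sgn})\big).$$
Without the $\mathbb Z/2$-equivariance, this is the category found for $\mathrm U(1,1)$ in [CDMN].

On the odd component, $e_1$ and $f_1$ generate $\operatorname{Mat}_2(k)$. Passing to $\ker e_1$ removes this factor. The remaining operators $e_0,f_0,E,F$ preserve $\chi$. So the odd component is the sum of two copies of the category of $\mathrm{SL}_2$-equivariant $\bigwedge(k^2)$-modules.

On even weights, the formulas (8) with $u=1$ send the spanning monomials $f^aF^bE^ce^d$, with $a,d\le1$, to nonzero multiples of Lusztig's basis elements $\mathsf F^{(a+2b)}\mathsf E^{(2c+d)}$. Each of the two copies is therefore $\operatorname{Rep}_{\mathbf i}(\mathrm{SL}_2)^{\rm even}$. This is the main theorem of [MT].
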